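# Heights on covers of semiabelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a generically finite cover of a completed semiabelian variety. We show that at algebraic points lying over a subgroup of finite rank, or near one, the height attached to a divisor on $X$ is asymptotically determined by the push-forward of that divisor. The degrees of the points are unrestricted. As an application, Vojta's theorem on integral points off a divisor extends to covers from which the divisor is removed on only one sheet.

Let $A$ be a semiabelian variety over $\overline{\mathbb Q}$, given by
$$0\to\mathbb G_m^\mu\to A\xrightarrow{\rho}A_0\to0.\tag{0.1}$$
A **completion** of $A$ will mean the associated bundle $\bar A=\bar A_\Sigma$ over $A_0$ whose fiber is a smooth projective toric variety $T_\Sigma$ dominating $(\mathbb P^1)^\mu$. It has finitely many $A$-orbits. We write $\hat h$ for the canonical height on $A$, recalled in §2.

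Let $\pi:X\to\bar A$ be a surjective, generically finite morphism from a normal projective variety. Call $\pi$ **adapted** if the set of points with infinite fiber contains no orbit. This holds if $\pi$ is finite or $A$ is abelian, and it can always be arranged by changing the completion (Lemma 2.1).

**Theorem 0.2.** *Let $\pi:X\to\bar A$ be adapted, let $N$ be a Cartier divisor on $X$, let $\Gamma\subseteq A(\overline{\mathbb Q})$ be a subgroup of finite rank, and let $\epsilon>0$. Then there exist $\delta>0$, a constant $c$, and a proper closed subset $Z\subset X$ such that*
$$\bigl|(\deg\pi)\,h_N(P)-h_{\pi_*N}(Q)\bigr|\le\epsilon\,\hat h(Q)+c$$
*for every $P\in X(\overline{\mathbb Q})\setminus Z$ whose image $Q=\pi(P)$ lies in $A$ and satisfies $\hat h(Q-\gamma)\le\delta\,\hat h(Q)$ for some $\gamma\in\Gamma$.*

**Corollary 0.3.** *Let $z$ be an algebraic function on $A$ and let $\epsilon>0$. At all $Q\in\Gamma$ outside a proper closed subset, the heights of any two values of $z$ differ by at most $\epsilon\hat h(Q)+O(1)$, whether or not these values are Galois conjugate.*

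To deduce this, take for $X$ an adapted model of the graph of $z$, and let $N=z^*(\infty)$.

For the application, let $V$ be a normal, geometrically integral, quasi-projective variety over a number field $k$. Let $\alpha:V\to A$ be dominant, with $\dim A>0$. Over $\overline{\mathbb Q}$, let $X^\circ$ be the normalization of $A$ in the algebraic closure of its function field inside that of $V$. A prime divisor of $X^\circ$ is **omitted** if its generic point is not in the image of $V$.

**Theorem 0.4.** *If the union of the images in $A$ of the omitted divisors has finite stabilizer, then the $S$-integral points on any model of $V$ are not Zariski-dense.*

When $\alpha$ is an open immersion, this is the essential case of the main theorem of [V2]. That theorem is due to Faltings [F] for abelian varieties.

On curves, Theorem 0.2 is classical and needs no group $\Gamma$. It belongs with Weil's decomposition theorem, as developed by Sprindžuk and Bombieri [B]. For birational $\pi$ it is an inequality for greatest common divisors of the kind conjectured by Silverman [S]. Such inequalities were proved for tori in [BCZ] and [L1], and for abelian surfaces by Levin [L2]. The main concern here is covers of higher degree, where the sheets must be shown to share the height equally.

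According to [L2, §1], proofs of Vojta's conjecture for points of bounded degree were announced in December 2026, by Alpöge and a collaborator and by OpenAI. They are not used here. Theorem 0.4 concerns points of bounded degree, so I claim for it only an independent proof. Theorem 0.2 lies outside the announced statements, because its exceptional set and constants do not depend on the degree of $P$.

The result falls short of the natural goal in unbounded degree, which is to extend the theorem of [V2] itself to integral division points, as conjectured by Grant and Ih. My method does not exclude extreme closeness to the divisor at a vanishing proportion of the conjugates of a point.

Section 1 gives examples, and Section 2 treats completions and intersection numbers. Section 3 puts the method of [F] and [V1] into a form that accepts any big divisor. The new step is in Section 4. It shows that, on a product of many factors, divisors with zero push-forward can be added at almost no cost in volume. Levin [L2] similarly uses many factors to make vanishing in codimension two inexpensive. Sections 5 and 6 prove the two theorems.

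## §1. Some examples

**Example 1.1.** The roots of $z^2-uz+w$ define an algebraic function on $\mathbb G_m^2$. At arbitrary algebraic points $(u,w)$ the heights of the two roots are unrelated. So a hypothesis such as closeness to $\Gamma$ is needed.

**Example 1.2.** Blow up $(1,1)$ on $(\mathbb P^1)^2$ and let $N$ be the exceptional curve. For coprime $a,b>0$, the point $(2^{an},2^{bn})$ has $h_N=n\log2+O(1)$ and $\hat h=2(a+b)n\log2$. Thus $Z$ must grow as $\epsilon$ shrinks.

**Example 1.3.** Blow up $(0,0)$ instead. The points $(2^a,2^b)$ with $0<a\le b\le2a$ are dense and have $h_N\ge a\log2-O(1)$, although $\pi_*N=0$. So $\pi$ must be assumed adapted.

## §2. Completions and intersection numbers

Let $\bar A_1$ be the completion with fiber $(\mathbb P^1)^\mu$. Its boundary $L_1=\sum_l([0]_l+[\infty]_l)$ is nef. Fix a symmetric very ample divisor $L_0$ on $A_0$. Then $L=\rho^*L_0+L_1$ is ample. We use the same letters for pull-backs of these divisors.

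By [V1, Prop. 2.6], the divisors $[0]_l-[\infty]_l$ have Weil functions $\lambda_{l,v}$ that are homomorphisms on $A$. The canonical height for $L$ is
$$\hat h(Q)=\hat h_0(\rho Q)+\sum_v\sum_l|\lambda_{l,v}(Q)|,$$
where $\hat h_0$ is the Néron–Tate height for $L_0$. Sums over $v$ always run over the places of a number field $k$ containing the data, with weights $[k_v:\mathbb Q_v]/[k:\mathbb Q]$.

The following is Tevelev's construction [T].

**Lemma 2.1.** *Let $\pi:X\to\bar A$ be a morphism from a projective variety whose image meets $A$. For every sufficiently fine completion $\bar A'$, the strict transform $\pi':X'\to\bar A'$ makes the map $A\times X'\to\bar A'$, $(a,x)\mapsto a+\pi'(x)$, flat. In particular, the inverse image in $X'$ of an orbit is empty or has the same codimension as the orbit.*

*Proof.* Translating the graph of $\pi$ by $-a$ gives an equivariant map from $A$ to the Hilbert scheme of $\bar A\times X$. The closure of the graph of this map is a bundle over $A_0$ with toric fiber. Hence the map extends to every sufficiently fine $\bar A'$. In the resulting flat family, the open part lying over $A\times X$ is isomorphic to $A\times X'$. ∎

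Let $V_1,\dots,V_m$ be projective varieties of dimension $e$, with maps to $\bar A_1$ that are generically finite onto images meeting $A$. Put $n=me$. Given positive integers $\mathbf s=(s_1,\dots,s_m)$, put $d_j=s_j^2$.

Let $q_j$ be the map from $\prod V_j$ to $\bar A_1$ through the $j$-th factor. Let $W$ be a resolution of the closure of the graph of the rational maps $d_jq_j-d_{j+1}q_{j+1}$, chosen to be an isomorphism over its smooth locus. On $W$ we have the nef class used in [V2, §3]:
$$M_{\mathbf s}=\sum_{j<m}(s_j\rho q_j-s_{j+1}\rho q_{j+1})^*L_0+\sum_{j<m}(d_jq_j-d_{j+1}q_{j+1})^*L_1.$$
For a divisor $N$ on $V_j$ write $N^{(j)}=d_j\operatorname{pr}_j^*N$, and put $H=\sum L^{(j)}$.

By the parallelogram law, $4H-M_{\mathbf s}$ is a sum of three kinds of terms:

- the classes $(s_j\rho q_j+s_{j+1}\rho q_{j+1})^*L_0$;
- nonnegative multiples of the $L_0^{(j)}$ and $L_1^{(j)}$;
- the effective divisors with Weil functions
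$$d_j|\lambda_{l,v}\circ q_j|+d_{j+1}|\lambda_{l,v}\circ q_{j+1}|-|d_j\lambda_{l,v}\circ q_j-d_{j+1}\lambda_{l,v}\circ q_{j+1}|\ge0.\tag{2.2}$$

The next lemma is a form of the homogeneity property from [V1].

**Lemma 2.3.** *Each intersection number $M_{\mathbf s}^{n-k}\cdot H^k$ equals $\prod d_j^e$ times its value at $\mathbf s=\mathbf 1$. It is unchanged when the maps $V_j\to\bar A_1$ are translated.*

*Proof.* By the projection formula, we may assume that the $V_j$ are subvarieties of a completion $\bar A_\Sigma$ that satisfies Lemma 2.1 for each of them. The toric terms of $M_{\mathbf s}$ and $H$ are boundary divisors on a toric modification of $\bar A_\Sigma^m$. They are given by piecewise linear functions $\varphi(d_1w_1,\dots,d_mw_m)$, with $\varphi$ independent of $\mathbf s$. By flatness, the class of the strict transform of $\prod V_j$ is the pull-back of the class of $\prod V_j$.

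The torsor $A\to A_0$ is defined by line bundles in $\operatorname{Pic}^0$, so it is topologically trivial. Thus $\bar A_\Sigma(\mathbb C)\cong T_\Sigma(\mathbb C)\times A_0(\mathbb C)$, compatibly with refinement of fans. Our number is therefore a sum of integrals over $\prod V_j$ of classes $x_{\mathbf s}\otimes y_{\mathbf s}$. Here $x_{\mathbf s}\in H^*(T_\Sigma^m)$ is the push-forward of a product of toric divisors, and $y_{\mathbf s}\in H^*(A_0^m)$.

We have $y_{\mathbf s}=(\prod[s_j])^*y_{\mathbf 1}$. Since $\prod[d_j]$ is finite and flat on $T_\Sigma^m$, we also have $x_{\mathbf s}=(\prod[d_j])^*x_{\mathbf 1}$. Now $[d_j]^*\otimes[s_j]^*$ multiplies classes of degree $b$ on $T_\Sigma\times A_0$ by $s_j^b$, and only $b=2e$ contributes to the integral. Finally, translation does not change homology classes. ∎

**Lemma 2.4.** *(a) The polynomial $(M_{\mathbf 1}+\eta H)^n$ vanishes to order at most $e$ at $\eta=0$.*

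*(b) If $m>e$ and the images $Y_j\subseteq A$ of the $V_j$ have finite stabilizers, then $M_{\mathbf 1}^n\ge1$.*

*Proof.* A point of $A^m$ is determined by its first coordinate and its successive differences. So the nef class $M_{\mathbf 1}+L^{(1)}$ is big. Since $(L^{(1)})^{e+1}=0$, some $M_{\mathbf 1}^{n-k}\cdot(L^{(1)})^k$ with $k\le e$ is positive. This gives (a).

For (b), the fiber of the difference map through $(y_j)$ is isomorphic to $\bigcap(Y_j-y_j)$. A positive-dimensional subvariety is not contained in $Y_j-y_j$ for general $y_j$, since it does not stabilize $Y_j$. Choosing the $y_j$ one at a time therefore makes this fiber finite. Hence $M_{\mathbf 1}$ is big. ∎

## §3. The main approximation result

We use adelically metrized line bundles, and give $L_0$ and $L_1$ their canonical metrics. These are semipositive; see [C] and [K] for $L_1$, whose Green function is $\sum_l|\lambda_{l,v}|$. A semipositive bundle is **nef** if all points have nonnegative height. For a nonzero section $u$, put $h(u)=\sum_v\log\|u\|_{v,\sup}$.

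We quote two results. The first follows from Yuan's inequality [Y, Thm. 2.2] and Minkowski's theorem. Yuan assumes ampleness; the nef case follows by adding a small ample bundle to both terms and approximating the metrics uniformly.

**(Y)** *Let $\bar F,\bar G$ be nef on a projective variety of dimension $n$, with $F-G$ big. For large divisible $\ell$ there is a nonzero section $u$ of $\ell(\bar F-\bar G)$ with*
$$h(u)\le\ell\,(\bar F^n\cdot\bar G)/\operatorname{vol}(F-G)+o(\ell).$$

The second is a consequence of Faltings' product theorem [F], in Evertse's explicit form [E].

**(E)** *Given $m,e$ and $\sigma>0$, there is $C_0$ with the following property. Let $\Phi\ne0$ be a form of multidegree $(a_1,\dots,a_m)$ on $(\mathbb P^e)^m$ over $\overline{\mathbb Q}$, with $a_j/a_{j+1}\ge C_0$. Suppose that $\Phi$ has index at least $\sigma$ at $(z_1,\dots,z_m)$, relative to the $a_j$. Then some $z_j$ is a zero of a nonzero form of degree at most $C_0$ and height at most $C_0(h(\Phi)+a_1)/a_j$.*

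To keep track of subvarieties of small height we use an ultrapower, in the spirit of Robinson and Roquette. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Limits, the symbols $o$ and $O$, and the phrase "almost all" refer to $\mathcal U$.

A sequence $Q_i\in A(\overline{\mathbb Q})$ is **near $\Gamma$** if $h_i:=\hat h(Q_i)\to\infty$ and $\hat h(Q_i-\gamma_i)=o(h_i)$ for some $\gamma_i\in\Gamma$. For such a sequence,
$$\rho(Q_i)/\sqrt{h_i}\quad\text{and}\quad(\lambda_{l,v}(Q_i))_{l,v}/h_i\quad\text{converge,}\tag{3.1}$$
in the norms $\hat h_0^{1/2}$ and $\sum_v\sum_l|\cdot|$ respectively. Indeed, each is bounded and lies at distance $o(1)$ from the finite-dimensional space spanned by the image of $\Gamma$.

The sequences of algebraic numbers of height $o(h_i)$ define a subfield $\mathbb F$ of the ultrapower of $\overline{\mathbb Q}$. It is algebraically closed. It is also uncountable, because it contains all sequences of roots of unity. A variety $V$ over $\mathbb F$ is represented by varieties $V_i$ over $\overline{\mathbb Q}$, and each constructible property of $V$ holds for almost all $V_i$.

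Let $X$ be a projective variety with a map $\pi:X\to\bar A_1$ that is generically finite onto its image. Let $P=(P_i)$ be **generic** in $X$, meaning that each proper closed subset is avoided by almost all $P_i$. Suppose that $Q_i=\pi(P_i)$ is near $\Gamma$. Since $L$ is big on $X$, the limit
$$\theta(N)=\lim h_N(P_i)/h_i$$
is finite for every $\mathbb Q$-Cartier divisor $N$, and $\theta(L)=1$.

Let $V$ be the **$\mathbb F$-locus** of $P$, that is, the smallest closed subvariety of $X_{\mathbb F}$ containing $P$. Its dimension $e$ is positive, since $\theta(L)\neq0$.

**Proposition 3.2.** *Let $m\ge2$, let $\mathcal N$ be a finite set of $\mathbb Q$-Cartier divisors on $X$, and let $I\in\mathcal U$. There exist $i_1,\dots,i_m\in I$ and weights $\mathbf s$ with the following property. On the variety $W$ formed from $V_{i_1},\dots,V_{i_m}$, the class*
$$\mathcal M=M_{\mathbf s}+\sum_jN_j^{(j)}$$
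*is not big for any $N_1,\dots,N_m\in\mathcal N$ with $\sum\theta(N_j)<0$.*

*Proof.* Add a small ample $\mathbb Q$-divisor to all members of $\mathcal N$, keeping the negative sums negative. It then suffices to contradict the assumption
$$\operatorname{vol}(\mathcal M)\ge c\prod d_j^e\tag{3.2.1}$$
for a fixed $c>0$.

Metrize each $N\in\mathcal N$ as a difference of nef bundles. Choose a nef $\bar E$ on $X$, with $E$ very ample, such that every $\bar E+\bar N-\bar L_0$ is nef. Embed $X$ by $E$, choosing coordinates so that $p=(x_0:\dots:x_e)$ is a finite morphism $V\to\mathbb P^e$. Put $z=(x_1/x_0,\dots,x_e/x_0)$. We need three facts, valid for almost all $i$.

(a) The height $h(V_i)$ is $o(h_i)$. Moreover,
$$\log\max_k|x_k|_v\le\log\max_{k\le e}|x_k|_v+b_{i,v}\quad\text{on }V_i,\qquad\sum_vb_{i,v}=o(h_i).$$
This holds because the Chow form of $V$, and integral equations for the $x_k$ over $\mathbb F[x_0,\dots,x_e]$, have coefficients in $\mathbb F$.

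(b) Fix a dense open subset of $V$, finitely many nonzero rational functions on $V$, and radii $\varrho_v\le1$, all but finitely many equal to $1$. Then $p$ has an analytic section through $P_i$ on an open polydisc of radius $r_{i,v}\le1$ about $z(P_i)$, with
$$\sum_v\log(1/r_{i,v})=O(h_i).$$
The section stays in the given open set and within projective distance less than $\varrho_v$ of $P_i$. Along it, the absolute values of the given functions are constant for finite $v$, and change by a factor at most $2$ for infinite $v$.

To see this, note that each function $g$ involved satisfies an equation $f(z,g)=0$ over $\mathbb F$ with $(\partial f/\partial g)(P)\ne0$. The values at $P_i$ of $z$, $g$ and $\partial f/\partial g$ have height $O(h_i)$. Newton's method gives the stated radii.

(c) For each $D$ there is $\eta_D>0$ such that no nonzero form of degree at most $D$ and height at most $\eta_Dh_i$ vanishes at $p(P_i)$. Otherwise the least such height would be $o(h_i)$, and the coordinates of $z(P)$ would be algebraically dependent over $\mathbb F$.

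*The choice of points.* We take the indices in a member of $\mathcal U$, with all ratios $h_{i_{j+1}}/h_{i_j}$ large. We then take a large number $\Lambda$ and integers $s_j$ with $d_jh_{i_j}/\Lambda$ close to $1$. Constants $C$ below are independent of these choices and of $\ell$. We write $o(\Lambda)$ for a quantity that these choices make an arbitrarily small multiple of $\Lambda$. For example, $d_1=o(\Lambda)$.

The tuple $\mathbf P=(P_{i_1},\dots,P_{i_m})$ is a point of $W$. By (3.1), its height for $\bar M_{\mathbf s}$ is $o(\Lambda)$. So, for a fixed $\kappa>0$,
$$h_{\bar{\mathcal M}}(\mathbf P)\le-\kappa\Lambda.\tag{3.2.2}$$

*A small section.* Put $\bar G=\sum\bar E^{(j)}$. Fix an integer $b>0$ such that all $bE-N-4L$ are ample. The decomposition of $4H-M_{\mathbf s}$ in §2 respects the canonical metrics. Using (2.2) and fixed generating sections of the other terms, we obtain for divisible $\ell$ a nonzero section $t$ of $\ell(b\bar G-\bar{\mathcal M})$ with
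$$h(t)\le C\ell d_1.\tag{3.2.3}$$

The divisors $[0]_l$ and $[\infty]_l$ are disjoint, and their difference comes from $\operatorname{Pic}^0(A_0)$. Hence $h_{\bar L_1}\ge-C(1+(\hat h_0\circ\rho)^{1/2})$ on all of $\bar A_1$. It follows that
$$h_{\bar M_{\mathbf s}}\ge-\sum_jd_j\,\hat h_0\circ\rho q_j-Cd_1\quad\text{on }W.$$
So $\bar{\mathcal M}+\bar G$ becomes a nef bundle $\bar F$ when its archimedean metrics are rescaled to raise heights by $Cd_1$.

By (3.2.3), we may replace the factors $\bar F$ in $\bar F^n\cdot\bar G$ one at a time by $(b+1)\bar G$, each time with error at most $Cd_1(G^n)$. Thus
$$\bar F^n\cdot\bar G\le C\bigl(\bar G^{n+1}+d_1(G^n)\bigr)\le C\Bigl(\prod d_j^e\Bigr)\Bigl(d_1+\sum_jd_jh(V_{i_j})\Bigr).$$
Now (Y), (3.2.1) and (a) give, for large divisible $\ell$, a nonzero section $u$ of $\ell\bar{\mathcal M}$ with $h(u)\le\ell\,o(\Lambda)$.

*The index.* A fixed adelically metrized line bundle has a frame with $\bigl|\log\|\cdot\|_v\bigr|\le c_v$ on every open ball of a suitable radius $\varrho_v$. Here $c_v=0$ and $\varrho_v=1$ outside a finite set of places. This follows from a model at finite places and from compactness at infinite ones.

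Apply this to the $\bar N_j$, to $\bar L_0$, and to the bundle $\bar{\mathcal P}=(x+y)^*\bar L_0-x^*\bar L_0-y^*\bar L_0$ on $A_0^2$. The isometry
$$(sx-s'y)^*\bar L_0\cong s^2x^*\bar L_0+s'^2y^*\bar L_0-ss'\bar{\mathcal P}$$
then provides frames for the abelian terms of $M_{\mathbf s}$.

For the toric terms, use a constant multiple of the canonical section. By (b), applied to the rational functions defining the Weil functions $\lambda_{l,v}\circ\pi$, these Weil functions vary by at most $c_v$ on our polydiscs.

Altogether, $\ell\bar{\mathcal M}$ has a frame on the product of the polydiscs with $\bigl|\log\|\cdot\|_v\bigr|\le C\ell d_1c_v$.

Take a nonzero Taylor coefficient of $u$ at $\mathbf P$, of order $(\alpha_1,\dots,\alpha_m)$, for which $\sum|\alpha_j|/d_j$ is minimal. It defines an element of the fiber of $\ell\mathcal M$ that does not depend on the frame. Cauchy's inequality at each place and the product formula give
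$$-\ell\,h_{\bar{\mathcal M}}(\mathbf P)\le h(u)+C\ell d_1+C\sum_j|\alpha_j|h_{i_j}.$$
With (3.2.2), this shows that $\sum|\alpha_j|/(\ell d_j)\ge1/C$.

*Conclusion.* Let $\Phi$ be the norm of $ut$ under $W\to(\mathbb P^e)^m$. It is a nonzero form of multidegree $((\deg p)^mb\ell d_j)_j$. Its coefficients are bounded by its supremum on the unit polydisc, so (a) gives $h(\Phi)\le\ell\,o(\Lambda)$.

Near the image of $\mathbf P$, the form $\Phi$ is the product of the local expansion of $u$ and a bounded meromorphic function, which is therefore holomorphic. So the index of $\Phi$ is at least a fixed $\sigma>0$.

When the ratios $d_j/d_{j+1}$ exceed $C_0$, statement (E) gives a form of degree at most $C_0$ and height $o(\Lambda)/d_j$ that vanishes at some $p(P_{i_j})$. This contradicts (c). There are only finitely many tuples $(N_j)$, so one choice of indices and weights serves for all of them. ∎

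## §4. Volumes

All divisors in this section are $\mathbb Q$-Cartier. We use the following facts from [La] about a projective variety of dimension $n$.

- Volume depends only on the numerical class, and $\operatorname{vol}^{1/n}$ is concave on big classes.
- *Fujita approximation:* a big class $\xi$ dominates nef classes $\beta$ on birational models with $\beta^n\to\operatorname{vol}\xi$.
- *Siu's inequality:* $\operatorname{vol}(F-G)\ge F^n-nF^{n-1}\cdot G$ for nef $F$ and $G$.
- *Hodge-type inequalities:* $(\beta^{n-k}\cdot R^k)/\beta^n\le((\beta^{n-1}\cdot R)/\beta^n)^k$ for nef $R$ and nef and big $\beta$.

**Lemma 4.1.** *Let $f:W\to W'$ be a surjective, generically finite morphism of normal projective varieties. If $f_*N=0$, then $\operatorname{vol}(f^*\xi+N)\le\operatorname{vol}(f^*\xi)$ for every divisor $\xi$ on $W'$.*

*Proof.* We may assume that $f^*\xi+N$ is big. We may also replace $W$ by an equivariant model of the Galois closure, since this multiplies both volumes by the same degree.

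Let $N'$ be the average of the conjugates of $N$. By concavity, $\operatorname{vol}(f^*\xi+N)\le\operatorname{vol}(f^*\xi+N')$. Since $N'$ is invariant and $f_*N'=0$, every component of $N'$ is contracted by $f$. The Stein factorization of $f$ is normal, so every section of $\ell(f^*\xi+N')$ is a section of $\ell f^*\xi$. ∎

The next lemma uses Siu's inequality to second order, as in [Y] and [BFJ]. The point is that its constants do not depend on the dimension.

**Lemma 4.2.** *Let $\xi$ be big. For $1\le j\le k$, let $N_j=N_j^+-N_j^-$ with $N_j^\pm$ nef, and put $R_j=N_j^++N_j^-$. Assume that*

1. *$\operatorname{vol}(\xi+aN_j)\le\operatorname{vol}\xi$ for all $j$ and all $a\in\mathbb Q$;*
2. *$\operatorname{vol}(\xi+\sum R_j)\le K_1\operatorname{vol}\xi$, where $K_1\le k$.*

*Then $\operatorname{vol}(\xi+N_j)\ge(1-2K_1^2/k^2)\operatorname{vol}\xi$ for some $j$.*

*Proof.* Let $\beta$ run through Fujita approximations of $\xi$, and put
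$$x_j=n(\beta^{n-1}\cdot R_j)/\beta^n,\qquad y_j=n(\beta^{n-1}\cdot N_j)/\beta^n.$$
Then $|y_j|\le x_j$ and $1+\sum x_j\le\operatorname{vol}(\xi+\sum R_j)/\beta^n$. Pass to a subsequence on which all these numbers converge. Choose $j$ with $x:=\lim x_j\le K_1/k\le1$, and put $y=\lim y_j$.

For rational $0\le a\le1$, apply Siu's inequality to $\beta+aN_j^+$ and $aN_j^-$. Together with the Hodge-type inequalities, it gives
$$\frac{\operatorname{vol}(\xi+aN_j)}{\beta^n}\ge1+ay_j-\sum_{r\ge1}n\binom{n-1}{r}\Bigl(\frac{ax_j}{n}\Bigr)^{r+1}\ge1+ay_j-ax_j\bigl(\exp(ax_j)-1\bigr).$$
The same argument applies to $-N_j$. In the limit,
$$\operatorname{vol}(\xi+aN_j)\ge(1+ay-2a^2x^2)\operatorname{vol}\xi\qquad(|a|\le1).$$
Taking $a$ small and of either sign, assumption 1 forces $y=0$. Now take $a=1$. ∎

Let $B\subseteq A$ be a semiabelian subvariety of dimension $e>0$, and let $\bar B$ be a completion of $B$ that maps to $\bar A_1$. Fix a rational $c>0$.

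Consider adapted maps $f_j:V_j\to\bar B$, and map $V_j$ to $\bar A_1$ by $f_j$ followed by a translation. Call a divisor $N_j$ on $V_j$ **balanced** if

- $f_{j*}N_j$ is numerically trivial, and
- $N_j=N_j^+-N_j^-$, with $N_j^\pm$ nef and $cL-N_j^+-N_j^-$ pseudo-effective.

**Proposition 4.3.** *For each rational $K>0$ there exist an even integer $m$ and a rational $\eta>0$ with the following property. For all $V_1,\dots,V_m$ as above, all balanced $N_j$, and all $\mathbf s$, there is a set $J$ of $m/2$ indices for which*
$$\xi_J=M_{\mathbf s}+\eta H+K\eta\sum_{j\in J}N_j^{(j)}$$
*is big.*

*Proof.* Put $K_1=4(1+cK)^e$. Choose an integer $k\ge4K_1^2$ and let $m=2k$.

By Lemma 2.3, the polynomial $v(\eta)=(M_{\mathbf s}+\eta H)^n$ depends on the $V_j$ and on $\mathbf s$ only through a positive scalar factor. By Lemma 2.4(a), we can fix $\eta$ so small that
$$v((1+cK)\eta)\le2(1+cK)^e\,v(\eta).\tag{4.3.1}$$

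We claim that, for $j\notin J$ and $a\in\mathbb Q$,
$$\operatorname{vol}(\xi_J+aN_j^{(j)})\le\operatorname{vol}\xi_J.\tag{4.3.2}$$
Subtracting the numerically trivial divisor $f_j^*f_{j*}N_j/\deg f_j$ from $N_j$, we may assume that $f_{j*}N_j=0$.

Let $W'$ be the normalized graph closure defined as in §2, with $V_j$ replaced by $\bar B$. The class $\xi_J$ is a pull-back under the generically finite map $f:W\to W'$. The group $B$ acts on $W'$, by translating the $j$-th coordinate and the adjacent differences, and the projection $W'\to\bar B$ is equivariant.

Let $Z_j\subset\bar B$ be the set where $f_j$ has infinite fibers. It has codimension at least two and contains no orbit. No prime divisor of $W'$ maps into $Z_j$. Indeed, over $B$ the projection is a product, so the inverse image of $Z_j$ has codimension at least two there. A prime divisor lying over the boundary is $B$-invariant, so its image contains an orbit.

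Over a small neighborhood of a point outside $Z_j$, a multiple of $N_j$ is the divisor of a function. The norm of this function to $\bar B$ is a unit, because $f_{j*}N_j=0$. Its norm from $W$ to $W'$ is the pull-back of that unit. Hence $f_*N_j^{(j)}=0$, and Lemma 4.1 gives (4.3.2).

Starting from $J=\emptyset$, we now enlarge $J$ one index at a time, maintaining
$$\operatorname{vol}\xi_J\ge(1-2K_1^2/k^2)^{|J|}\,v(\eta).$$
For $|J|\le k$, the right side is at least $v(\eta)/2>0$.

If $|J|<k$, choose $k$ indices outside $J$ and consider the corresponding divisors $K\eta N_j^{(j)}$. Adding all their positive and negative parts to $\xi_J$ gives a class dominated by $M_{\mathbf s}+(1+cK)\eta H$. By (4.3.1), its volume is at most $K_1\operatorname{vol}\xi_J$. Lemma 4.2 therefore supplies the next index. ∎

## §5. Proof of Theorem 0.2

We first need a version of the Mordell–Lang theorem with moving subvarieties. For rational points on abelian varieties such a result is due to McQuillan; see [L2, §2].

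**Lemma 5.1.** *If $Q=(Q_i)$ is near $\Gamma$, then its $\mathbb F$-locus $Y$ in $A$ is a translate of a semiabelian subvariety $B$ defined over $\overline{\mathbb Q}$.*

*Proof.* The identity component $B$ of the stabilizer of $Y$ is defined over $\overline{\mathbb Q}$, by [V2, Lemma 5.14]. Suppose that $Y/B$ has positive dimension. Then the image of $Q_i$ in $A/B$ does not have height $o(h_i)$. Homomorphisms increase heights by at most a bounded factor [V2, Prop. 2.3]. So the image sequence is near the image of $\Gamma$ and defines the same field $\mathbb F$.

We may therefore assume that $Y$ has finite stabilizer and dimension $e>0$. Let $X\subseteq\bar A_1$ be the smallest closed subvariety over $\overline{\mathbb Q}$ containing $Q$, and take $m=e+1$.

For indices in a suitable member of $\mathcal U$, Lemmas 2.3 and 2.4(b) give $M_{\mathbf s}^n\ge\prod d_j^e$. Also,
$$M_{\mathbf s}^{n-1}\cdot H\le4^{n-1}H^n\le C\prod d_j^e.$$
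By Siu's inequality, $M_{\mathbf s}-\eta H$ is big for a fixed $\eta>0$ and all $\mathbf s$. This contradicts Proposition 3.2 with $\mathcal N=\{-\eta L\}$. ∎

We now prove the theorem. Put
$$N'=(\deg\pi)N-\pi^*\pi_*N,$$
so that $\pi_*N'=0$. Suppose that the theorem fails for some $\epsilon$. Enumerate the proper closed subsets of $X$. Choose $P_i$ outside the first $i$ of them, violating the inequality with $\delta=1/i$ and $c=i$.

Since $L$ is big on $X$, we have $h_i\to\infty$. Thus $P$ is generic, its image $Q$ is near $\Gamma$, and $\theta(N')\ne0$. After changing the sign of $N'$ if necessary, $\theta(N')<0$.

By Lemma 5.1, the $\mathbb F$-locus of $Q$ is $B+t$ for some $t\in A(\mathbb F)$. This coset lies in no proper subvariety defined over $\overline{\mathbb Q}$. Since $\mathbb F$ is uncountable, we may choose $t$ to be a generic point of $A$ over $\overline{\mathbb Q}$.

Choose a completion $\bar B$ that maps to $\bar A$, and let $\tau:\bar B_{\mathbb F}\to\bar A_{\mathbb F}$ be this map followed by translation by $t$. Let $Z_\pi\subset\bar A$ be the set where $\pi$ has infinite fibers.

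Each of the finitely many orbits of $\bar B$ maps into an orbit of $\bar A$, on which $A$ acts transitively. Since $t$ is generic and $\pi$ is adapted, counting dimensions shows that
$$\tau^{-1}(Z_\pi)\text{ has codimension at least two and contains no orbit.}\tag{5.2}$$

Let $U\subseteq A$ be a dense open set over which $\pi$ is finite and étale. Consider the irreducible components of
$$\{(x,b)\in\pi^{-1}(U)\times B:\ \pi(x)=b+t\}.$$
Let $V^1,\dots,V^r$ be the normalizations of their closures in $(X\times\bar B)_{\mathbb F}$. One of them, say $V^1$, is birational to the $\mathbb F$-locus $V$ of $P$. By (5.2), the maps $f^\nu:V^\nu\to\bar B$ are adapted.

We show that $f^1_*N'$ is numerically trivial. Locally over $\bar A\setminus Z_\pi$, the divisor $N'$ is defined by a function whose norm is a unit. The pull-back of this norm by $\tau$ is the product of the norms for the $f^\nu$. By (5.2), therefore,
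$$\sum_\nu f^\nu_*N'=0.$$
As $t$ varies, the total family of the sets above is isomorphic to $\pi^{-1}(U)\times B$, which is irreducible. So the $V^\nu$ are conjugate over $\overline{\mathbb Q}(t)$. Conjugation acts trivially on numerical classes on $\bar B$, because $\bar B$ is defined over $\overline{\mathbb Q}$. The summands are thus numerically equivalent to one another, and each is numerically trivial.

Write $N'=N^+-N^-$ with $N^\pm$ ample. Choose $c$ so that $cL-N^+-N^-$ is equivalent to an effective $\mathbb Q$-divisor on $X$. This divisor does not contain $V$, since $P$ is generic. Hence $N'$ is balanced on $V^1_i$ for all $i$ in some $I\in\mathcal U$.

Choose $K$ with $1+K\theta(N')/2<0$, and take $m$ and $\eta$ from Proposition 4.3. Apply Proposition 3.2 with
$$\mathcal N=\{\eta L,\ \eta L+K\eta N'\}.$$
For every set $J$ of $m/2$ indices, the sum of the values of $\theta$ belonging to $\xi_J$ is
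$$m\eta\bigl(1+K\theta(N')/2\bigr)<0.$$
So there are indices in $I$ and weights for which none of these classes $\xi_J$ is big. Bigness is a birational invariant, so this contradicts Proposition 4.3. ∎

## §6. Integral points

**Lemma 6.1.** *Let $\Gamma\subseteq A(k)$ be finitely generated, let $Q_i\in\Gamma$ be generic in $A$, and let $Z\subset\bar A$ be a closed subscheme containing no orbit.*

*(a) If $Z$ has codimension at least two, then $h_Z(Q_i)=o(h_i)$.*

*(b) In any case, $\lambda_{Z,v}(Q_i)=o(h_i)$ for each place $v$ of $k$.*

*Proof.* By Northcott's theorem, $h_i\to\infty$. In case (a), the normalized blow-up of $Z$ is adapted and its exceptional divisor has zero push-forward. So Theorem 0.2 applies.

For (b), choose $u\in k^*$ with $|u|_v<1$. There are integers $n_i\in[h_i,2h_i]$ for which $(Q_i,u^{n_i})$ is generic in $A\times\mathbb G_m$, since each fixed hypersurface excludes boundedly many choices for almost all $i$. Apply (a) to $Z\times\{0\}\subset\bar A\times\mathbb P^1$. The term at $v$ gives
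$$\min\bigl(\lambda_{Z,v}(Q_i),\,-n_i\log|u|_v\bigr)\le o(h_i).$$
The second entry is at least a fixed positive multiple of $h_i$, so the first is $o(h_i)$. ∎

*Proof of Theorem 0.4.* We may enlarge $k$ and $S$ freely. If the integral points are dense, choose a generic sequence of them. Their images $Q_i$ lie in the finitely generated group of $S$-integral points of $A$.

Let $g:V\to X^\circ$ be the natural map. Let $D$ be the union of the omitted divisors, and let $\Delta$ be its image in $A$. Let $Z_0\subseteq\Delta$ be the closure of the image of $g(V)\cap D$. It has codimension at least two in $A$.

By Lemma 2.1, choose $\bar A$ so that $\bar\Delta$ contains no orbit. Normalize $\bar A$ in the function field of $X^\circ$, blow up the closure of $D$, and normalize again. The resulting map $\pi:X\to\bar A$ is finite outside $\bar\Delta$, so it is adapted. Let $N$ be the effective Cartier divisor on $X$ obtained from the closure of $D$, and let $P_i\in X$ be the images of our integral points.

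On $V$, the set $g^{-1}(D)$ is contained in $\alpha^{-1}(Z_0)$. So the ideal of the former contains a power of the ideal of the latter. This remains true on the model after enlarging $S$. At places in $S$, we use instead that $N$ is supported over $\bar\Delta$. Together with Lemma 6.1, these facts give
$$-O(1)\le h_N(P_i)\le C\,h_{\bar Z_0}(Q_i)+C\sum_{v\in S}\lambda_{\bar\Delta,v}(Q_i)+O(1)=o(h_i).$$
By Theorem 0.2, $h_{\pi_*N}(Q_i)=o(h_i)$.

On the other hand, $\pi_*N\ge\bar\Delta$. The divisor $\bar\Delta$ is big by [V2, Lemma 5.9], since it contains no orbit and has finite stabilizer. Therefore $h_{\pi_*N}(Q_i)\gg h_i$, a contradiction. ∎
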